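\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}

\title[Kummer rigidity]{Kummer rigidity for automorphisms of projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\bra}[1]{\left\langle #1\right\rangle}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\leb}{Leb}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Real}{Re}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{question}[prop]{Question}

\begin{document}

\begin{abstract}
Let $f$ be an automorphism of a complex projective manifold of any dimension, with simple action on cohomology. We prove that its measure of maximal entropy is singular with respect to Lebesgue measure, unless $f$ comes from an affine map of an abelian variety. This extends the theorem of Cantat and Dupont on surfaces. The proof rests on a study of the Fatou directions of Green currents along unstable manifolds.
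\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Background}
Let $X$ be a complex projective manifold of dimension $k$ and $f$ an automorphism of $X$. Its dynamical degree $d_p$ is the spectral radius of $f^*$ on $H^{p,p}(X)$. The sequence $(d_p)$ is log-concave and $d_0=d_k=1$. One says that $f$ has {\em simple action on cohomology} if one degree $d_s$ is larger than all the others, and if $d_s$ is a simple eigenvalue of $f^*$ on $H^{s,s}(X)$ and the only one of that modulus. This holds for automorphisms of positive entropy of surfaces and of hyperk\"ahler manifolds, and it is stable under products. By the work of Dinh, Sibony and De Th\'elin \cite{ds-green, ds-super, dt, dtd}, such an $f$ has a unique measure of maximal entropy $\mu$. This measure is mixing, its entropy is $\log d_s$, and its Lyapunov exponents satisfy
$$\chi_1\geq\cdots\geq\chi_s>0>\chi_{s+1}\geq\cdots\geq\chi_k.$$

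There is one classical way to make $\mu$ absolutely continuous. We call $(X,f)$ a {\em Kummer example} if there are an abelian variety $A$, a finite group $G$ of automorphisms of $A$, and a birational morphism $X\to A/G$ conjugating $f$ to a map induced by an affine automorphism of $A$.

In several settings, affine maps of tori are known to be the only source of absolute continuity. For rational maps of $\mathbb P^1$ this is due to Zdunik \cite{zdunik}, and for endomorphisms of $\mathbb P^k$ to Berteloot and Dupont \cite{bd}. Cantat and Dupont \cite{cd} proved that an automorphism of a projective surface with $\mu\ll\leb$ is a Kummer example. Filip and Tosatti \cite{ft} treated all K3 surfaces by means of Ricci-flat metrics. Jang \cite{jang} adapted their method to projective hyperk\"ahler manifolds on which $\mu$ is the volume measure. To our knowledge, the general problem has remained open.

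\begin{question}\label{q:main}
In arbitrary dimension, does $\mu\ll\leb$ imply that $(X,f)$ is a Kummer example?
\end{question}

\subsection{Several rates of expansion}
The cases above share a special feature: the ratios $d_p/d_{p-1}$ are all equal for $1\leq p\leq s$. When $\mu\ll\leb$, Pesin's formula and De Th\'elin's inequality \cite{dt} read
\begin{equation}\label{eq:pesin}
\chi_1+\cdots+\chi_s=\tfrac12\log d_s,\qquad \chi_s\geq\tfrac12\log (d_s/d_{s-1}).
\end{equation}
With a single ratio, this determines all positive exponents. Moreover the Green $(1,1)$ currents then provide a nef and big class, which controls every direction.

Both facts are lost when the ratios differ. Relation \eqref{eq:pesin} leaves room for $\chi_1<\frac12\log d_1$. The Green $(1,1)$ current $T$ satisfies $T^{m+1}=0$ for some $m<s$, so it is degenerate along unstable manifolds. The currents attached to the slower rates are not known to be positive, or even to have measure coefficients.

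\subsection{Results and methods}
We answer Question \ref{q:main} with no assumption on these ratios or on the geometry of $X$. Jordan blocks in $H^{1,1}(X)$ are allowed.

\begin{thm}\label{thm:main}
Let $f$ be an automorphism of a complex projective manifold $X$ of dimension $k$, with simple action on cohomology, and let $\mu$ be its measure of maximal entropy. The following are equivalent:
\begin{enumerate}[i.]
\item $\mu$ is not singular with respect to Lebesgue measure;
\item $\mu$ has Hausdorff dimension $2k$;
\item $\chi_p=\frac12\log(d_p/d_{p-1})$ for $1\leq p\leq k$;
\item $(X,f)$ is a Kummer example.
\end{enumerate}
\end{thm}

The main implication is {\em i}$\,\Rightarrow\,${\em iv}. Our starting point is Dujardin's work on Fatou directions for endomorphisms of $\mathbb P^k$ \cite{duj}. He views an invariant current as an invariant field of tangent spaces, and he bounds the expansion along this field by a mass computation and the Borel--Cantelli lemma. The mechanism is the following: where $T^{m+1}=0$, an arbitrarily large multiple of the potential of $T$ is invisible along $T^m$.

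We apply this mechanism inside unstable manifolds, to a function which measures the local scaling exponent of $T$. This function is built with Kiselman's Legendre transform \cite{kis}. It is very far from being plurisubharmonic, but it is so along $T^m$. As a result the scaling exponent cannot change along the Fatou directions, and we can carry information from points that are typical for $T^m$ to points that are typical for $\mu$ (Proposition \ref{prop:key}). We deduce that $T$ is flat on unstable manifolds and that its Fatou directions form a holomorphic foliation there. We then repeat the argument on the leaves, and obtain a Euclidean structure on almost every unstable manifold (Theorem \ref{thm:flat}).

Two further steps are needed. First, these Euclidean leaves have bounded geometry over a Zariski open set (Theorem \ref{thm:bounded}). We replace the missing nef class by classes that are big on complete intersections, and use a maximum principle. Secondly, the stable and unstable structures fit together into holomorphic charts (Theorem \ref{thm:charts}).

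\subsection{Outline and credits}
Section \ref{sec:prel} collects preliminaries. Sections \ref{sec:fatou}, \ref{sec:geometry} and \ref{sec:product} contain the three steps just described, and Section \ref{sec:end} completes the proof.

Besides \cite{duj}, we borrow the following ideas. The general plan (flat leaves, compactness, product structure) is that of \cite{cd}. Step 3 in the proof of Theorem \ref{thm:flat} is a matrix form of Ledrappier's convexity argument \cite{led}. Siu's inequality is applied to sums of iterates of an ample class as in Xie \cite{xie}. Lemma \ref{lem:fourier} is the regularity argument of Hurder and Katok \cite{hk}. The vanishing of the twist in Proposition \ref{prop:flags} is in the spirit of Ghys \cite{ghys}.

\section{Preliminaries on Green currents and Pesin theory}\label{sec:prel}

\subsection{Green currents}
We put $dd^c=i\partial\overline\partial$ and identify real $(1,1)$ forms with Hermitian forms, so that $dd^c\abs z^2=\abs{dz}^2$. Fix a K\"ahler form $\omega$ in a very ample class and let $\omega_n=(f^n)^*\omega$. The same letters denote cohomology classes.

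Split the real N\'eron--Severi space as $N=N^+\oplus N^0\oplus N^-$, according to whether the eigenvalues of $f^*$ have modulus $>1$, $=1$ or $<1$. Choose smooth representatives $h(\alpha)$ and functions $w_\alpha$, linear in $\alpha\in N$, with $f^*h(\alpha)=h(f^*\alpha)+dd^cw_\alpha$. As in \cite{ds-green}, for $\alpha\in N^+$ we set
$$\theta(\alpha)=h(\alpha)+dd^cv_\alpha,\qquad v_\alpha=\sum_{n\geq0}w_{(f^{-n-1})^*\alpha}\circ f^n .$$
The function $v_\alpha$ is H\"older continuous and $f^*\theta(\alpha)=\theta(f^*\alpha)$. We define $\theta$ on $N^-$ by using $f^{-1}$. These currents need not be positive, but they can be restricted to any complex submanifold. If $\omega^+$ is the component of $\omega$ in $N^+$, then for $n\geq0$
\begin{equation}\label{eq:omegan}
\omega_n=\theta((f^n)^*\omega^+)+h(\beta_n)+dd^c\widetilde w_n,
\end{equation}
where $\norm{\beta_n}$ and $\norm{\widetilde w_n}_\infty$ grow at most polynomially.

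For a positive closed current $S$, put $\theta(\alpha)\wedge S=h(\alpha)\wedge S+dd^c(v_\alpha S)$. We call $\theta(\alpha_1)\wedge\cdots\wedge\theta(\alpha_q)$ a {\em positive product} if, for each $i\leq q$, the product of the first $i$ factors is positive. Since the action on cohomology is simple, the class $Z=\lim d_s^{-n}\omega_{-n}^{k-s}$ exists and is nonzero.

\begin{lem}\label{lem:mass}
Let $W$ be a complex manifold of dimension $s$ immersed in $X$. Assume that $S=\theta(\alpha_1)\wedge\cdots\wedge\theta(\alpha_q)$ is a positive product on $f^n(W)$ for all $n\geq0$.
\begin{enumerate}[i.]
\item If $q+j\leq s$, the mass of $(f^n)^*(S\wedge\omega^j)$ on a compact subset of $W$ is at most $d_{q+j}^{\,n}e^{o(n)}$.
\item For every test function $\phi$ on $W$ there is a number $\nu(\phi)$, independent of $S$, such that for $\beta_i\in N$
$$d_s^{-n}\int\phi\,(f^n)^*\big(S\wedge h(\beta_1)\wedge\cdots\wedge h(\beta_{s-q})\big)\longrightarrow\nu(\phi)\,(\alpha_1\cdots\alpha_q\,\beta_1\cdots\beta_{s-q}\, Z).$$
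The limit is zero if $S\wedge\theta(\beta_1)=0$ on every $f^n(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ be the characteristic polynomial of $f^*$ on $H^{j,j}(X)$. Then
\begin{equation}\label{eq:rec}
P(f^*)\omega^j=dd^c\Xi,\qquad \Xi\text{ smooth},\quad \pm\Xi\leq C\omega^{j-1}.
\end{equation}
By Stokes' formula, $\int\phi\,\omega_n^j\wedge\omega^{s-j}$ satisfies the linear recurrence given by $P$, up to an error bounded by the local mass of $\omega_n^{j-1}$. The roots of $P$ have modulus at most $d_j$, and $d_{j-1}\leq d_j$. This gives {\em i} for $q=0$, by induction on $j$. For $q\geq1$ write $\theta(\alpha_q)=h(\alpha_q)+dd^cv_{\alpha_q}$. Since $v_{\alpha_q}\circ f^n$ is bounded, integration by parts reduces the case $(q,j)$ to the cases $(q-1,j+1)$ and $(q-1,j)$.

For the same reason, exchanging a factor $\theta$ with the corresponding $h$ changes the integral in {\em ii} by at most $d_{s-1}^{\,n}e^{o(n)}$. We are left with $\int\phi\,(f^n)^*\Omega$ for a smooth closed $(s,s)$ form $\Omega$. If $\Omega\cdot Z=0$, the class of $\Omega$ is killed by a polynomial whose roots have modulus $<d_s$, and the recurrence gives $o(d_s^n)$. If this class is the dominant eigenvector, the recurrence shows that $d_s^{-n}\int\phi\,(f^n)^*\Omega$ converges.
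\end{proof}

\subsection{Unstable manifolds}
{\em From now on, until \S\ref{subs:equiv}, we assume that $\mu\ll\leb$.} Let $\lambda_1>\cdots>\lambda_e$ be the distinct positive exponents. We write vectors of the unstable space $E^u_x$ as $(z^{(1)},\ldots,z^{(e)})$ according to the Oseledets splitting, and call the $z^{(l)}$ {\em blocks}. A biholomorphism is {\em triangular} if its $l$-th component has the form $A_lz^{(l)}+g_l(z^{(l+1)},\ldots,z^{(e)})$, with $A_l$ linear. Its Jacobian is then constant. We use three standard facts.

\begin{enumerate}[(P1)]
\item Normal forms \cite{jv, ks}. There is a measurable family of biholomorphisms $\xi_x:E^u_x\to W^u(x)$, tangent to the identity, in which $f$ and the changes of chart $\xi_{x'}^{-1}\xi_x$ are triangular and polynomial. The coefficients of $f$ are tempered. Hence on the unit ball the $l$-th component of $f^n$ is bounded by $e^{n\lambda_l+o(n)}\Vert(z^{(l)},\ldots,z^{(e)})\Vert$.
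\item Conditional measures \cite{ls, ly}. For a measurable partition subordinate to $W^u$, the conditional measures of $\mu$ are normalized Lebesgue measures in these charts. (This is the usual formula for the densities, the Jacobian being constant.) There is such a partition $\cP$ which is refined by $f^{-1}\cP$.
\item A measurable function which is constant on unstable manifolds is constant a.e. Indeed it is measurable for the Pinsker algebra \cite{ly}, and the mixing measure $\mu$ is Bernoulli \cite{led}.
\end{enumerate}

We will modify the charts by triangular maps, which does not affect (P2). An {\em invariant lamination} $L$ is an $f$-invariant measurable partition of almost every unstable manifold into parallel affine subspaces. Put $\cP_L(x)=\cP(x)\cap L(x)$. For a.e. $x$ this is a bounded neighborhood of $x$ in $L(x)$, on which the conditional measure is Lebesgue measure. As $n\to\infty$, the sets $f^n\cP_L(f^{-n}x)$ increase to $L(x)$, and the sets $f^{-n}\cP_L(f^nx)$ shrink exponentially.

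For $\alpha\in N^-$, the current $\theta(\alpha)=(f^{-n})^*\theta((f^n)^*\alpha)$ vanishes on unstable manifolds, because its potentials on a compact piece can be taken arbitrarily small. Symmetric statements hold for stable manifolds.

\subsection{Two consequences of recurrence}
Let $\sigma$ be a measurable field of multilinear forms on invariant subquotients of $TX$ or on their duals. We say that $\sigma$ has {\em weight} $\kappa$ if its iterates span a finite dimensional space on which all eigenvalues of $f^*$ have modulus $e^\kappa$.

\begin{lem}\label{lem:weight}
If $\sigma$ has weight $\kappa$, then a.e. $\sigma(v_1,\ldots,v_q)=0$ whenever the $v_i$ lie in Oseledets spaces whose exponents have sum $\kappa'\neq\kappa$.
\end{lem}

\begin{proof}
Write $\sigma=(f^n)^*\sigma_n$. When $f^n(x)$ lies in a set where a basis of the span is bounded, we get $\abs{\sigma(v_1,\ldots,v_q)}\leq e^{n(\kappa'-\kappa)+o(\abs n)}$. Let $n$ tend to $+\infty$ or $-\infty$ along such times.
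\end{proof}

\begin{lem}\label{lem:liouville}
Let $A$ be an invariant lamination on whose leaves $f$ and the changes of chart are affine and block diagonal. Let $F$ be an invariant lamination refining $A$, and $\alpha\in N^+$. For a.e. $x$ and every test form $\phi$ on $A(x)$, if the function
$$P(t)=\bra{\theta(\alpha)|_{A(x)},\phi(\cdot-t)},\qquad t\in F(x),$$
satisfies $\Delta^2P=0$, then it is constant.
\end{lem}

\begin{proof}
Let $B_R$ be the ball of radius $R$ in $A(x)$. For large $R$ there is $n\leq C\log R$ such that $f^{-n}(B_R)$ lies in the unit ball at $f^{-n}(x)$, and such that on this unit ball the currents $\theta(\beta)$, $\norm\beta\leq1$, have potentials bounded by a fixed constant. So there is a finite measurable function $C_1(x)$ such that, for all $R\geq1$, $\theta(\alpha)$ has a potential on $B_R$ bounded by $C_1(x)R^C$. In particular $P$ is a polynomial.

Now choose $x'$ according to $\mu$, and $y'$ according to the conditional measure on $\cP_F(x')$. Put $x=f^n(x')$ and $y=f^n(y')$. All four points have law $\mu$. On the $l$-th block, $f^n$ multiplies norms by $e^{n\lambda_l+o(n)}$, both at $x'$ and at $y'$. Thus, with probability tending to $1$, both $C_1(y)$ and the distortion of the change of chart from $x$ to $y$ are $e^{o(n)}$. In that case $\abs{P(y)}\leq C_\phi e^{o(n)}$.

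It follows that for a.e. $x$ there are $\delta>0$ and infinitely many $n$ such that this bound holds on half of the ellipsoid $f^n(B_\delta\cap F(f^{-n}x))$. By the Remez inequality it holds on the whole ellipsoid, which contains a ball of radius $e^{cn}$ with $c>0$. Hence $P$ is constant.
\end{proof}

\section{Fatou directions along unstable manifolds}\label{sec:fatou}

\subsection{Euclidean coordinates}

\begin{thm}\label{thm:flat}
There are numbers $a_1\geq\cdots\geq a_r>0$, classes $\alpha_1,\ldots,\alpha_r\in N^+$ and, on almost every unstable manifold, global holomorphic coordinates
$$z=(z_1,\ldots,z_r)\in E_1\oplus\cdots\oplus E_r,\qquad E_j=\cc^{m_j},$$
well defined up to translations and unitary maps of the $E_j$, with the following properties. Let $L_j$ be the lamination by the level sets of $z_{<j}=(z_1,\ldots,z_{j-1})$. Let $K_j\subset N^+$ be the space of classes $\alpha$ such that $\theta(\alpha)$ vanishes on almost every leaf of $L_j$.
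\begin{enumerate}[i.]
\item The map $f$ is affine and preserves each $L_j$. It acts on $TL_j/TL_{j+1}$ as a similarity of ratio $e^{a_j}$, and $E_j$ lies in the Oseledets space of exponent $a_j$.
\item On the leaves of $L_j$ we have $\theta(\alpha_j)=\abs{dz_j}^2$. Modulo $K_j$, the class $\alpha_j$ is a limit of ample classes.
\item For $V\in E_j$ we have $\theta(\alpha_j)(\cdot,\overline V)=\bra{dz_j,V}$ on the whole unstable manifold.
\item If $\alpha\in c\alpha_j+K_j$, then on the unstable manifold $\theta(\alpha)$ has a potential of the form
$$c\abs{z_j}^2+2\Real\bra{Bz_{<j},z_{\geq j}}+g(z_{<j}),$$
where $g$ is continuous, $B$ is linear, and $\norm B$ depends only on $\alpha$.
\end{enumerate}
\end{thm}

Thus $L_{j+1}$ is the foliation by the Fatou directions of $\theta(\alpha_j)$ inside $L_j$. We make no claim on the regularity of $g$.

\begin{proof}
We construct $z_j$, $a_j$ and $\alpha_j$ by induction on $j$. Assume that the previous ones satisfy {\em ii}, and that the following holds after a triangular change of the charts affecting only the blocks of exponent $\geq a_{j-1}$.
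\begin{itemize}
\item[-] Each $z_i$, $i<j$, is a linear function of the block of exponent $a_i$. Together they exhaust the blocks of exponent $>a_{j-1}$.
\item[-] Under $f$ (resp. a change of chart), $z_i$ is transformed by a similarity of ratio $e^{a_i}$ (resp. $1$), plus a linear function of the earlier coordinates of the same block.
\end{itemize}
Put $L=L_j$ and assume that $\ell=\dim L>0$.

\medskip
\noindent{\bf Step 1.} A positive invariant current on $L$.

The space $K_j$ is invariant. By the Jordan normal form, the norm of $\omega_n$ in $N/K_j$ is comparable to $n^be^{2an}$ for some $a$ and $b$, and $a\leq a_{j-1}$ if $j>1$. By \eqref{eq:omegan}, on a compact subset $Y$ of a typical leaf,
$$\int_Y\norm{df^n|_{L}}^2d\leb\leq C\int_Y\omega_n\wedge\omega^{\ell-1}\leq e^{2n\max(a,0)+o(n)}.$$
As in \cite{duj}, the Borel--Cantelli lemma shows that the exponents along $L$ are at most $\max(a,0)$. They are positive, so $a>0$.

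The classes $\alpha\in N^+/K_j$ such that $\theta(\alpha)\geq0$ on almost every leaf form a closed convex cone containing no line. By \eqref{eq:omegan}, the cluster values of $n^{-b}e^{-2an}\omega_n$ lie in this cone, and they stay away from $0$. So the Ces\`aro limit of this sequence is a nonzero eigenvector in the cone. Put $a_j=a$, and lift this limit to a class $\alpha_j$ in the generalized eigenspace of $e^{2a}$. The current $T=\theta(\alpha_j)|_L$ is positive and nonzero, and $f^*T=e^{2a}T$.

We denote by $N_j$ the generalized eigenspace of $e^{2a}$ in $\re\alpha_j+K_j$. We denote by $F=F_j$ the intersection of $TL$ with the block of exponent $a$, which a priori could be zero.

\medskip
\noindent{\bf Step 2.} The current $T$ does not vanish along $F$.

This relies on the following result, proved in \S\ref{subs:key}. Here $\sigma_{T'}$ is the trace measure.

\begin{prop}\label{prop:key}
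Let $T'\leq T$ be a nonzero measurable family of positive closed currents on the leaves of $L$, with H\"older continuous potentials, such that $f^*T'=e^{2a}T'$. Then there is no $\e>0$ such that $\sigma_{T'}(B(x,\rho))=O(\rho^{2\ell+\e})$ for a.e. $x$.
\end{prop}

Suppose that such a $T'$ vanishes on the leaves of $F$. By positivity and closedness, it has a potential depending only on the blocks of exponent $<a$. These blocks have not been modified. By (P1) there is $\delta>0$ such that, in these variables, $f^n$ maps the ball of radius $e^{-n(a-\delta)}$ into the unit ball. So $T'$ has a potential of size $O(e^{-2na})$ on the small ball, whenever $f^n(x)$ lies in a suitable set of positive measure. The ratio of consecutive return times tends to $1$, so this contradicts the proposition. Hence
\begin{equation}\label{eq:nonzero}
T'|_F\neq0\ \text{ for every $T'$ as in Proposition \ref{prop:key}}.
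\end{equation}
In particular $F\neq0$ and $T|_F\neq0$.

\medskip
\noindent{\bf Step 3.} The restriction of $T$ to a leaf of $F$ has constant coefficients.

Let $M(x)$ be the mean value of $T|_F$ on $\cP_F(x)$. It is a nonnegative Hermitian form on $F$. The mean value on $f^{-1}\cP_F(fx)$ is $M_1(x)=e^{-2a}df_x^*M(fx)$. Countably many of these smaller atoms cover $\cP_F(x)$ up to a Lebesgue null set. Therefore
\begin{equation}\label{eq:super}
\mathbb E(M_1\,|\,\cP_F)\leq M.
\end{equation}
So $\ker M\subset\ker M_1$. The two ranks have the same law, hence the kernels are equal. They form an invariant subbundle, whose codimension $m_j$ in $F$ is positive by \eqref{eq:nonzero}.

On the quotient, put $R=M^{-1}M_1$. Then $\log\det R$ is the sum of $\log\abs{\det df}^2-2am_j$ and of a measurable coboundary. The first term has mean zero, because all exponents on $F$ equal $a$. By \eqref{eq:super}, $\int\trace R\,d\mu\leq m_j$. So the coboundary has an integrable positive part, and thus has mean zero. We obtain
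$$\int(\trace R-m_j-\log\det R)\,d\mu\leq0.$$
The integrand is positive unless $R$ is the identity. Hence $M_1=M$, and there is equality in \eqref{eq:super}.

By iteration, $T|_F$ and the constant form $M$ have the same mass on all atoms of $f^{-n}\cP_F$ in $\cP_F(x)$, and no mass is left outside. These atoms shrink, so $T|_F=M$ on $\cP_F(x)$. By invariance this holds on the whole leaf. By continuity of the potential, $T$ is constant on every leaf of $F$ in a typical unstable manifold.

\medskip
\noindent{\bf Step 4.} The coordinate $z_j$.

Write points of a leaf of $L$ as $(v,y)$, with $v\in F$ and $y$ in the slower blocks. A potential $u$ of $T$ is the sum of a Hermitian form $Q_y(v)$ and of a function pluriharmonic in $v$. Averaging over circles shows that $u(0,y)+Q_y(v)$ is psh in $y$. Dilating $v$, we see that $Q_y(v)$ is psh in $y$, hence belongs to $W^{1,1}_{\rm loc}$. Its derivative in $y$ is a tensor of weight $2a$, evaluated on exponents with sum $>2a$. By Lemma \ref{lem:weight}, $Q_y=Q$ does not depend on $y$.

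Smooth $T$ by convolution, and let $Y$ be a constant vector in the $y$ direction. Then $T(Y,\overline Y)$ is nonnegative and pluriharmonic in $v$, hence independent of $v$. For $V\in F$, the function $T(Y,\overline V)$ is pluriharmonic in $v$. It is bounded in $v$ by the Cauchy--Schwarz inequality, so it is also independent of $v$. Thus $T$ is invariant under translations along $F$. By Cartan's formula, the $(1,0)$ current $T(\cdot,\overline V)$ is closed. So it is a closed holomorphic form on the leaf.

We now extend these forms to $W^u$. Let $\alpha\in N_j$, let $u_\alpha$ be a potential of $\theta(\alpha)$ on $W^u$, and let $A$ be the lamination parallel to the blocks of exponent $\geq a$. By Step 3 and Lemma \ref{lem:liouville}, $\theta(\alpha)|_A$ is invariant under translations along $F$. Hence the derivative $\overline Vu_\alpha$ is pluriharmonic along $A$ and along $L$. These directions span, so $\overline Vu_\alpha$ is harmonic, and $\eta=\theta(\alpha)(\cdot,\overline V)$ is a smooth form on $W^u$.

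Constant vector fields $V'$ tangent to $A$ remain constant under $f$ and under changes of chart. So the Lie derivative of $\eta$ along $V'$ and the differential of $\eta(V')$ are tensors. They have weight $2a$ and involve exponents with sum $>2a$, so they vanish. Likewise $\eta(V')=0$ if $V'$ has exponent $>a$. Therefore $\eta$ is the sum of a constant form on the block of exponent $a$ and of a form in the slower blocks. The latter is closed and holomorphic, as one sees on $L$.

Let $z_j$ consist of primitives of the forms $\theta(\alpha_j)(\cdot,\overline V)$, where $V$ runs through a $Q$-orthonormal family spanning a complement of $\ker Q$ in $F$. A triangular change in the block of exponent $a$ makes $z_j$ linear. If $\alpha\in N_j\cap K_j$ or $V\in\ker Q$, then $\eta$ vanishes on $L$, so it is a constant combination of the earlier $dz_i$ of this block. This gives the required transformation rule for $z_j$.

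By Bessel's inequality, $T'=T-\abs{dz_j}^2$ is positive. It is invariant and vanishes along $F$, so $T'=0$ by \eqref{eq:nonzero}. The induction step is complete.

\medskip
\noindent{\bf Step 5.} Conclusion.

When the induction stops, $f$ and all changes of chart are affine and block diagonal. Define, by descending induction on $j$,
\begin{equation}\label{eq:Ej}
E_j=\{V\in F_j:\ \theta(\alpha_i)(V,\overline{V'})=0\text{ for all }i>j\text{ and }V'\in E_i\}.
\end{equation}
This is a complement of $TL_{j+1}$ in $TL_j$. Redefine $z_j$ by using an orthonormal basis of $E_j$. Then {\em i}, {\em ii} and {\em iii} hold.

Let $\alpha\in c\alpha_j+K_j$. By Lemma \ref{lem:liouville} with $A=W^u$ and $F=L_j$, the current $\theta(\alpha)$ is invariant under translations along $L_j$. So for $V\in TL_j$ the form $\theta(\alpha)(\cdot,\overline V)$ is closed and holomorphic. By the same lemma with $F=W^u$, its coefficients are constant. This yields the potential in {\em iv}. Finally $\norm B$ depends only on the unstable manifold, so it is constant by (P3).
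\end{proof}

\subsection{The scaling exponent along Fatou directions}\label{subs:key}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Assume that such an $\e$ exists. Let $m\geq1$ be the largest integer such that $S=(T')^m$ is nonzero on almost every leaf, and put $q=\ell-m$. By ergodicity,
\begin{equation}\label{eq:degenerate}
T'\wedge S=0.
\end{equation}
Let $J=\exp2(\chi_{s-\ell+1}+\cdots+\chi_s)$ be the growth rate of volume along $L$, and let $\Lambda=Je^{-2am}$.

The positive product $\Pi=\theta(\alpha_1)^{m_1}\wedge\cdots\wedge\theta(\alpha_{j-1})^{m_{j-1}}$ is a multiple of the volume form in $z_{<j}$. By \eqref{eq:pesin}, $f^*\Pi=(d_s/J)\Pi$. We apply Lemma \ref{lem:mass} to $\Pi\wedge\theta(\alpha_j)^m$, and then use Fubini's theorem and the Borel--Cantelli lemma. On compact subsets of almost every leaf of $L$, this gives the mass bounds
\begin{equation}\label{eq:masses}
\norm{S\wedge\omega_n^q}\leq\Lambda^ne^{o(n)},\qquad \norm{S\wedge\omega_n^{q-1}}=O(\Lambda_1^n)\ \text{ if }q\geq1,
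\end{equation}
for some $\Lambda_1<\Lambda$.

Fix a typical $x$, and scale the chart of $L(x)$ so that $\cP_L(x)\subset B_1$. Let $u$ be a potential of $T'$ on $B_3$, of H\"older exponent $\gamma$. By taking a maximum, we extend it to a psh function on $\cc^\ell$ which is quadratic near infinity.

\medskip
\noindent{\bf Step 1.} A Legendre transform.

Let $\mathsf k$ be the Bessel kernel, that is, the decaying fundamental solution of $1-\Delta$. It is a radial probability density with exponential decay. Put $u_\rho(z)=\int u(z+\rho y)\mathsf k(y)dy$. Then $u_\rho$ increases with $\rho$, and
\begin{equation}\label{eq:bessel}
\rho^2\Delta u_\rho=u_\rho-u.
\end{equation}
For small $t>0$ we set
$$U=\inf_{0<\rho<1}(u_\rho-t\log\rho),\qquad G=\frac{U-u}{t\log(1/t)}.$$
The function $(z,\zeta)\mapsto u_{\abs{e^\zeta}}(z)$ is psh and independent of $\operatorname{Im}\zeta$. So $U$ is psh, by Kiselman's minimum principle \cite{kis}. It is also continuous. Taking $\rho=t^{1/\gamma}$ shows that $0\leq G\leq C$ on $B_3$, uniformly in $t$.

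Fix $\frac1{2+\e}<c'<c<\frac12$. By assumption and Jensen's formula, there is a set $Y\subset\cP_L(x)$ of positive Lebesgue measure on which $u_\rho-u\leq C\rho^{2+\e}$. Taking $\rho=t^{1/(2+\e)}$ and using H\"older continuity, we get for small $t$
\begin{equation}\label{eq:onY}
G\leq c'\ \text{ on the $t^{1/\gamma}$-neighborhood of }Y.
\end{equation}

\medskip
\noindent{\bf Step 2.} The set $\{G<c\}$ is small for the trace measure of $S$.

If $G(z)<c$, there is $\rho>t^c$ with $u_\rho(z)-u(z)<t\log(1/t)$. Fix now $\rho=t^c$ and $\delta=t^{1-2c}\log(1/t)$. By monotonicity, $\{G<c\}$ is contained in $O=\{u_\rho<u+\delta\rho^2\}$. By \eqref{eq:bessel}, $dd^cu_\rho\leq C\delta\abs{dz}^2$ on $O$.

Let $S'=(T')^{m-1}\wedge(\abs{dz}^2)^{q}$ and $w=\max(u+\delta\rho^2,u_\rho)-u_\rho$. Then $0\leq w\leq\delta$, and the usual inequality for a maximum of psh functions gives
$$dd^cw\wedge S'\geq\mathbf 1_O\,(T'-dd^cu_\rho)\wedge S'.$$
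Integrating against a cut-off function, we find $\kappa>0$ such that
\begin{equation}\label{eq:small}
\sigma_S(B_2\cap\{G<c\})\leq C\delta\leq Ct^\kappa.
\end{equation}

\medskip
\noindent{\bf Step 3.} It remains small for $S\wedge\omega_n^q$.

Put $G_1=\max(G,\abs z^2-1)$ and $G_2=\max(G_1,c)$. The function $\phi=G_2-G_1$ has compact support in $B_2$, satisfies $0\leq\phi\leq\mathbf 1_{\{G<c\}}$, and equals $(c-G)^+$ on $B_1$. Let $b_n=\int\phi\,S\wedge\omega_n^q$. We claim that for some $\kappa'>0$ and all $n\geq\log(1/t)$,
\begin{equation}\label{eq:upper}
b_n\leq Cn^C\Lambda^nt^{\kappa'}.
\end{equation}
If $q=0$ this follows from \eqref{eq:small}, since \eqref{eq:masses} forces $\Lambda\geq1$.

Let $q\geq1$. The functions $u+t\log(1/t)G_i$ are maxima of psh functions. By \eqref{eq:degenerate} we therefore have
$$dd^cG_i\wedge S\geq0,\qquad i=1,2.$$
This is where the Fatou directions enter. Since the $G_i$ are bounded uniformly in $t$, integration by parts and \eqref{eq:masses} show that $dd^cG_i\wedge S\wedge\omega_n^{q-1}$ has mass $O(\Lambda_1^n)$ on $B_2$. So by \eqref{eq:rec} in bidegree $(q,q)$, the sequence $(b_n)$ satisfies the recurrence given by $P$ with an error $O(\Lambda_1^n)$, uniformly in $t$.

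We can divide $P$ by the factors whose roots have modulus $>\Lambda$. Indeed $b_n\leq\Lambda^ne^{o(n)}$, so these factors are inverted by summing the errors over future times, and the new error is still $O(\Lambda_1^n)$. Solving the remaining recurrence from a time $i\leq n$, we obtain
$$b_n\leq Cn^C\Lambda^{n-i}\Big(\max_{i\leq i'\leq i+\deg P}b_{i'}+\Lambda_1^i\Big).$$
By \eqref{eq:small}, $b_{i'}\leq C^{i'+1}t^\kappa$. Taking for $i$ a small multiple of $\log(1/t)$ proves \eqref{eq:upper}.

\medskip
\noindent{\bf Step 4.} A lower bound.

Put $\sigma=S\wedge\omega^q$, so that $S\wedge\omega_n^q=e^{-2amn}(f^n)^*\sigma$. The set where $\sigma(\cP_L(y))>0$ contains its preimage under $f$. It is not null, because $S\neq0$, so it has full measure.

Let $P_n(y)=f^{-n}\cP_L(f^ny)$. The Jacobian of $f^n$ is constant on each leaf and grows like $J^n$. Hence
$$\frac1n\log\frac{\sigma(\cP_L(f^ny))}{\leb(P_n(y))}\longrightarrow\log J$$
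in $\mu$-measure, and so almost everywhere along a subsequence. We may assume that this holds at almost every $y\in Y$.

Take $t=e^{-n/C_0}$ with $C_0$ large. For $n$ in the subsequence and for most $y\in Y$, the atom $P_n(y)$ has diameter less than $t^{1/\gamma}$. By \eqref{eq:onY}, $\phi\geq c-c'$ on it. Summing over these atoms gives $b_n\geq\Lambda^ne^{-o(n)}$. This contradicts \eqref{eq:upper}.
\end{proof}

\section{Geometry of unstable manifolds}\label{sec:geometry}

\subsection{Bounded geometry}
From now on $\xi_x:\cc^s\to W^u(x)$ is the Euclidean parametrization of Theorem \ref{thm:flat}, centered at $x$. By item {\em i} of that theorem and (P3), in these coordinates
\begin{equation}\label{eq:contract}
\norm{df^{-n}}\leq Ce^{-cn}\qquad(n\geq0),
\end{equation}
with $C$ and $c>0$ independent of $x$.

Averaging a nonnegative function over the Euclidean balls of radius $R$ in $W^u$, or in the leaves of some $E_j$, preserves its integral with respect to $\mu$. To see this, apply Fubini's theorem on the atoms of $f^n\cP$ and let $n\to\infty$.

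\begin{thm}\label{thm:bounded}
The function $x\mapsto\norm{d\xi_x(0)}^2$ is $\mu$-integrable, and it is locally essentially bounded on a Zariski open set $X_0\neq\emptyset$.
\end{thm}

\begin{cor}\label{cor:plaques}
For a.e. $x_0$ there is $\rho>0$ such that, for a.e. $x$ near $x_0$, the maps $\xi_x|_{B_\rho}$ are uniformly bi-Lipschitz embeddings. Their tangent spaces are arbitrarily close to $E^u_{x_0}$ if $\rho$ and the neighborhood are small.
\end{cor}

\begin{proof}[Proof of the corollary]
The bound of the theorem holds at almost every point of a typical leaf, hence at every point. So for $x$ in a compact subset of $X_0$, the maps $\xi_x$ are uniformly Lipschitz on a fixed ball. Let $\xi$ be a limit of such maps as $x\to x_0$. It suffices to show that $\xi$ is an immersion into $W^u(x_0)$.

Fix a compact subset of $X_0$ of positive measure. When $f^{-n}(x_0)$ belongs to it, \eqref{eq:contract} shows that $f^{-n}\circ\xi$ has derivative $O(e^{-cn})$. The gaps between these times are $o(n)$. So the image of $f^{-n}\circ\xi$ shrinks exponentially, and for large $n$ it lies in the local unstable manifold of $f^{-n}(x_0)$. Thus $\xi=\xi_{x_0}\circ g$ with $g$ holomorphic.

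Item {\em ii} of Theorem \ref{thm:flat} passes to the limit, because the potentials are continuous. By induction on $j$, the map $g$ sends leaves of $L_j$ into leaves of $L_j$ and preserves $\abs{dz_j}^2$ on them. Hence $dg$ is invertible.
\end{proof}

The proof of the theorem needs an algebraic lemma, which is proved in \S\ref{subs:big}.

\begin{lem}\label{lem:big}
Let $1\leq j\leq r$ and $\ell=\dim L_{j+1}$. There is a class $\beta\in c\alpha_j+K_j+N^-$, with $c>0$, with the following property. Through each point $x$ of a nonempty Zariski open set passes a smooth complete intersection $D$ of codimension $\ell$, carrying a function $\psi_D\leq0$ such that
$$\theta(\beta)+dd^c\psi_D\geq\omega\ \text{ on }D.$$
Moreover $\psi_D(x)$ is bounded below, locally uniformly in $x$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Let $X_0$ be the intersection of the Zariski open sets given by the lemma. Fix a typical $x\in X_0$, and let $\varphi$ be a potential of $\xi_x^*\omega$ on $\cc^s$. Below, constants $C$ do not depend on $x$, and $C(x)$ is locally bounded on $X_0$.

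For continuous functions on $\cc^s$, we write $u\preceq u'$ if $u'-u+\psi$ is psh for some $\psi\leq0$ with $\psi(0)\geq-C(x)$. This relation is transitive and additive. It is preserved by restriction to a linear subspace and by pull-back under a linear projection. If $u$ is a potential of $\theta(\beta)$ for a fixed class $\beta$, then $u\preceq C\varphi$, because $v_\beta$ is bounded.

We prove by descending induction on $j$ that there is a continuous function $g(z_{\leq j})\succeq0$ such that
\begin{equation}\label{eq:Ij}
\abs{z_{>j}}^2+g\preceq C\big(\varphi+\abs{z_{\leq j}}^2\big)\quad\text{and}\quad\varphi\preceq C\big(\abs z^2+g\big).
\end{equation}
For $j=r$ take $g=\varphi$. Assume \eqref{eq:Ij} for some $j\geq1$, and take $\beta$ and $D$ from Lemma \ref{lem:big}. By Theorem \ref{thm:flat}, $\theta(\beta)$ has a potential
$$u=c\abs{z_j}^2+2\Real\bra{Bz_{<j},z_{\geq j}}+g'(z_{<j}).$$

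On the analytic set $\Gamma=\xi_x^{-1}(D)$, which contains $0$, the function $u-\varphi+\psi_D\circ\xi_x$ is psh. Combine this with the first relation in \eqref{eq:Ij}, and absorb the mixed term of $u$ by the Cauchy--Schwarz inequality. We find $\psi\leq0$, with $\psi(0)\geq-C(x)$, such that
$$H=C_1g'+C_2\abs{z_{\leq j}}^2-g-\tfrac12\abs{z_{>j}}^2+\psi$$
is psh on $\Gamma$. The first three terms depend only on $z_{\leq j}$. So $H\to-\infty$ as $z_{>j}\to\infty$, locally uniformly in $z_{\leq j}$.

Let $H^*(z_{\leq j})$ be the supremum of $H$ on the fiber of $\Gamma$ over $z_{\leq j}$, with $\sup\emptyset=-\infty$. This function is upper semicontinuous, and we claim that it is psh. Let $\Delta$ be a closed affine disk in the space of $z_{\leq j}$, and $p$ a harmonic polynomial on it. Suppose that $H^*-p$ is larger somewhere inside $\Delta$ than on $\partial\Delta$. Then $H-p$ attains its maximum over $\Gamma\cap(\Delta\times\cc^\ell)$ on a compact set lying over the interior. Since $\Gamma$ is locally defined by $\ell$ equations, this intersection contains a germ of curve through each point of the compact set. By the maximum principle, these germs lie in the compact set. This is impossible at a point where $\abs z$ is largest, and the claim follows.

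The claim says that $g\preceq C_1g'+C_2\abs{z_{\leq j}}^2$. By \eqref{eq:Ij} we get $\varphi\preceq C_3g'+C_4\abs z^2$. Restricting to $z_{\geq j}=0$ shows that $g''=g'+C\abs{z_{<j}}^2\succeq0$ for a suitable $C$. So the second relation holds at rank $j-1$, with $g''$.

For the first relation, add $\abs{z_{>j}}^2\preceq C(\varphi+\abs{z_{\leq j}}^2)$ to a large multiple of $u\preceq C\varphi$. The term $\abs{z_j}^2$ on the right is absorbed by the left side, and the mixed term is absorbed as before. This completes the induction.

For $j=0$ we obtain $\varphi\preceq C\abs z^2$. Thus on every complex line through $0$, and for every $R$,
\begin{equation}\label{eq:nevanlinna}
\frac1{2\pi}\int_0^{2\pi}\varphi(Re^{i\vartheta})\,d\vartheta-\varphi(0)\leq CR^2+C(x).
\end{equation}
In particular the image of the unit disk has area at most $C(x)$. The curvature of $\omega$ is bounded, so $\log\norm{\xi_x'}^2+C\varphi$ is subharmonic on this line. The submean inequality and \eqref{eq:nevanlinna} now give $\norm{d\xi_x(0)}\leq C(x)$.

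Finally, by \eqref{eq:nevanlinna} the averages of $\norm{d\xi_x}^2$ over $B_R$ have upper limit at most $C$ as $R\to\infty$, for a.e. $x$. Averaging preserves integrals. Applying Fatou's lemma to truncations, we get $\int\norm{d\xi_x(0)}^2d\mu\leq C$.
\end{proof}

\subsection{Big classes on complete intersections}\label{subs:big}
We use Siu's inequality \cite[Thm 2.2.15]{laz}: if $H$ and $H'$ are nef $\mathbb Q$-divisors on a projective manifold of dimension $n$ and $H^n>nH^{n-1}H'$, then $H-H'$ is big.

\begin{proof}[Proof of Lemma \ref{lem:big}]
For $1\leq i\leq r+1$ let $\zeta_i=\alpha_1^{m_1}\cdots\alpha_{i-1}^{m_{i-1}}Z$, viewed as a multilinear form on $N$. Let $\Pi_i$ be the corresponding positive product on $W^u$. It is a multiple of the volume form in $z_{<i}$. We apply item {\em ii} of Lemma \ref{lem:mass} with a nonzero $\phi\geq0$.

Since $f^*\Pi_{r+1}=d_s\Pi_{r+1}$, we have $\nu(\phi)\zeta_{r+1}>0$. The case $S=1$, $\beta_i=\omega$ gives $\nu(\phi)\geq0$. Hence each $\zeta_i$ is nonzero and nonnegative on ample classes, and so it is positive on them. If $\kappa\in K_i$, then $\Pi_i\wedge\theta(\kappa)=0$, so $\zeta_i\kappa=0$.

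For $i\leq j$, the form $I_i=\zeta_i\omega^\ell$ has degree $n_i=m_i+\cdots+m_j$. We claim that there are nef classes $H_i$, arbitrarily close to $\re_{>0}\alpha_j+K_j$, such that
\begin{equation}\label{eq:ratio}
I_i(H_i^{n_i})>2k\,I_i(H_i^{n_i-1}\omega).
\end{equation}
We argue by descending induction. For $i=j$, the class $t\alpha_j$ satisfies \eqref{eq:ratio} for large $t$, because $I_j(\alpha_j^{m_j})=\zeta_{j+1}\omega^\ell>0$. For $i<j$ we have $I_i\alpha_i^{m_i}=I_{i+1}$, and $I_i\alpha_i^{m_i+1}=0$ since $\alpha_i\in K_{i+1}$. Comparing the coefficients of $t^{m_i}$ shows that $t\alpha_i+H_{i+1}$ satisfies \eqref{eq:ratio} for large $t$. In both cases we then replace $\alpha_i$ by an ample class close to it modulo $K_i$. The form $I_i$ does not see $K_i$, and $K_i\subset K_j$. Also $\alpha_i\in K_j$ when $i<j$. This proves the claim.

Now put $H=H_1+e^{-\delta n}\omega_{-n}$, with $\delta>0$ small. The distance from the second term to $N^-$ tends to $0$ as $n\to\infty$. Expand $H^{k-\ell}\omega^\ell$ and $H^{k-\ell-1}\omega^{\ell+1}$ in powers of $\omega_{-n}$. Since $d_s$ is the only largest degree, the power $k-s$ dominates, and $d_s^{-n}\omega_{-n}^{k-s}\to Z$. So for large $n$, \eqref{eq:ratio} gives
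$$H^{k-\ell}\omega^\ell>2k\,H^{k-\ell-1}\omega^{\ell+1}.$$
After a small perturbation, $H$ is rational and ample. By Siu's inequality, $H-2\omega$ is big on every smooth intersection $D$ of $\ell$ hyperplane sections. Choose $\beta\in\re_{>0}\alpha_j+K_j+N^-$ so close to $H$ that $\beta-H+\omega$ is ample.

A multiple of $H-2\omega$ has a nonzero section on the generic member of the family of such $D$. This section spreads out to sections $\mathsf s_D$, for $D$ in a Zariski open set. We take for $\psi_D$ the appropriate multiple of $\log\norm{\mathsf s_D}$, plus a fixed continuous function, minus a constant. The pairs $(x,D)$ with $x\in D$ and $\mathsf s_D(x)\neq0$ form a nonempty Zariski open subset of the incidence variety. The projection of this variety to $X$ is a submersion. So the image of this subset is Zariski open, and local sections of the projection give the locally uniform bound.
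\end{proof}

\section{Holomorphic product structure}\label{sec:product}

We apply the previous results to $f^{-1}$ as well. This gives coordinates $w_1,\ldots,w_{r'}$ on stable manifolds, with associated objects $L'_j$, $E'_j$ and $\alpha'_j$. Let $Q$ be the measurable Hermitian metric on $TX$ which is the orthogonal sum of the two Euclidean metrics. By Theorem \ref{thm:bounded}, $\tau=\trace_Q\omega$ is $\mu$-integrable.

\subsection{Weak stable and weak unstable leaves}

\begin{lem}\label{lem:fourier}
Let $\nu$ be a signed measure on a ball in $E\times E'$, where $E$ and $E'$ are Euclidean spaces. Assume that $\nu$ is an average of measures with smooth densities on graphs over $E$, and also an average of such measures on graphs over $E'$. Assume that the graphs have slope at most $1/2$, and that the graphs and densities are bounded in every $C^n$ norm. Then $\nu$ has a smooth density, with local bounds depending only on these data.
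\end{lem}

\begin{proof}
Multiply $\nu$ by a cut-off function. A covector $\zeta$ has norm at least $c\abs\zeta$ on all tangent spaces of one of the two families. Repeated integration by parts along this family gives $\widehat\nu(\zeta)=O(\abs\zeta^{-n})$ for every $n$.
\end{proof}

By Corollary \ref{cor:plaques} and (P2), the lemma applies to $\mu$ near a typical point. So there is a ball $U$ on which $\mu$ has a smooth positive density and $Q$ is comparable to $\omega$. We will shrink $U$ finitely many times without notice.

\begin{prop}\label{prop:flags}
For $1\leq j\leq r+1$ there is a measurable partition $M_j$ of almost all of $U$ into complex submanifolds, tangent a.e. to $TL_j\oplus E^s$, whose germs are invariant under the returns to $U$. For $j\leq r$, on almost every leaf of $M_j$ there is a holomorphic submersion $z_j$, with uniform bounds, whose fibers are the leaves of $M_{j+1}$ and such that $\theta(\alpha_j)=\abs{dz_j}^2$.
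\end{prop}

\begin{proof}
Start with $M_1=\{U\}$, and assume that $M_j$ is constructed. By Fubini's theorem, the conditional measure $\mu_M$ on a typical leaf $M$ is comparable to volume. It is an average of Euclidean volumes on plaques of $L_j$, and also on stable plaques.

Let $u$ be a local potential of $\theta(\alpha)$, with $\alpha\in N_j$. It is bounded and pluriharmonic on stable plaques. On plaques of $L_j$ it is pluriharmonic up to a multiple of $\abs{z_j}^2$. Lemma \ref{lem:fourier} applies to $\mu_M$ and to $u\mu_M$. So $u|_M$ is smooth, with uniform bounds.

The tensor $\theta(\alpha_j)|_M$ has weight $2a_j$, and $a_j$ is the largest exponent along $M$. By Lemma \ref{lem:weight} and Theorem \ref{thm:flat}, it is a nonnegative form of rank $m_j$, with kernel $\mathcal K=TL_{j+1}\oplus E^s$ a.e. Its nonzero eigenvalues are bounded below, so the rank is constant on $M$. As the form is closed, $\mathcal K$ is tangent to a smooth foliation with complex leaves.

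The obstruction to the holomorphy of $\mathcal K$ is its twist, a tensor $\mathcal K\otimes\overline{TM/\mathcal K}\to TM/\mathcal K$. It is invariant, so it has weight $0$. The two normal factors have the same exponent $a_j$, and no exponent of $\mathcal K$ is zero. By Lemma \ref{lem:weight} the twist vanishes, and the foliation is holomorphic. The form $\theta(\alpha_j)$ descends to a K\"ahler metric on the leaf space. This metric is flat, since a plaque of $E_j$ is a flat transversal. This defines $z_j$ and $M_{j+1}$.
\end{proof}

Define $M'_j$ and $w_j$ in the same way for $f^{-1}$. Let $M_{ij}$ be the partition by the transverse intersections of leaves of $M_i$ and $M'_j$. On a typical leaf, $(z_i,w_j)$ is a holomorphic submersion. The level sets of $z_i$ are leaves of $M_{i+1,j}$, and those of $w_j$ are leaves of $M_{i,j+1}$. By Fubini's theorem, all conditional measures are comparable to volume. By invariance, the germ of $M_{ij}$ is defined at $\mu$-almost every point of $X$.

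\subsection{Affine charts}

\begin{defi}
An affine chart of a leaf of $M_{ij}$ is a local holomorphic parametrization $\Phi(z,w)$ such that:
\begin{itemize}
\item[-] almost every horizontal (resp. vertical) slice is mapped affinely into a leaf of $L_i$ (resp. $L'_j$);
\item[-] the Oseledets spaces, the $TL_l$ for $l\geq i$, and the $TL'_l$ for $l\geq j$ are a.e. constant in the chart.
\end{itemize}
\end{defi}

Two affine charts differ locally by an affine map, and $f$ sends affine charts to affine charts. We will extend them by means of the following result.

\begin{thm}[Rothstein, Shiffman \cite{shiffman}]\label{thm:rothstein}
Let $\Sigma$ be a ball, $B\subset\cc^m$ a ball, and $\Phi:\Sigma\times B\dashrightarrow X$ a meromorphic map. If $\Phi(p,\cdot)$ extends meromorphically to $\cc^m$ for a.e. $p\in\Sigma$, then $\Phi$ extends meromorphically to $\Sigma\times\cc^m$.
\end{thm}

\begin{lem}\label{lem:extend}
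Assume that almost every leaf of $M_{ij}$ in $U$ has an affine chart. Then for almost every leaf, the chart extends to a meromorphic map $\Phi$ on the whole affine space, with the following properties.
\begin{enumerate}[i.]
\item The map $\Phi$ is locally an affine chart on an open set containing almost every horizontal and almost every vertical slice.
\item The spaces $E_l$ ($l\geq i$) and $E'_l$ ($l\geq j$) and the metric $Q$ are a.e. constant.
\item For $V\in E_l$, the current $(\Phi^*\theta(\alpha_l))(\cdot,\overline V)$ is the constant form $Q(\cdot,\overline V)$. The same holds for $\alpha'_l$ and $E'_l$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x=\Phi(z,w)$ be typical, and take a large ball in the horizontal slice through $(z,w)$. For a suitable $n$, the point $f^{-n}(x)$ lies in $U$, and the affine chart $\Phi'$ at this point covers the preimage under $f^n$ of the corresponding piece of leaf. Up to an affine map, $f^n\circ\Phi'$ continues $\Phi$ as an affine chart to a neighborhood of the large ball. The same argument works for vertical slices. We apply Theorem \ref{thm:rothstein} horizontally and then vertically, and obtain the extension and {\em i}.

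Let $\alpha\in N_l$ and $V\in F_l$, and let $u\in L^1_{\rm loc}$ be a potential of $\Phi^*\theta(\alpha)$. Almost every slice meets the indeterminacy set in codimension at least $2$, so $u$ restricts on it to a potential of $\theta(\alpha)$. By Theorem \ref{thm:flat}, $\overline Vu$ is pluriharmonic on almost every slice of either kind. Hence $\eta=(\Phi^*\theta(\alpha))(\cdot,\overline V)$ is smooth.

By Lemma \ref{lem:weight}, $\eta$ vanishes on the Oseledets spaces of exponent different from $a_l$. The derivatives of its remaining coefficients vanish as well, because no exponent is zero. So $\eta$ is constant. These forms determine $E_l$ and $Q$ through \eqref{eq:Ej}, which gives {\em ii} and {\em iii}.
\end{proof}

\begin{thm}\label{thm:charts}
For all $i$ and $j$, almost every leaf of $M_{ij}$ in $U$ has an affine chart. In particular $U$ itself has one.
\end{thm}

\begin{proof}
If $i=r+1$ or $j=r'+1$, the leaves are Euclidean plaques and there is nothing to prove. We proceed by descending induction on $i+j$. Let $M$ be a typical leaf of $M_{ij}$, with $i\leq r$ and $j\leq r'$. Call {\em sheets} the level sets of $z_i$ and of $w_j$ in $M$. The two families span $TM$. Almost every sheet has an affine chart in which $Q$ is the standard metric. These charts are uniformly bi-Lipschitz, because $Q$ is comparable to $\omega$.

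Fix $l>i$, and put $E=E_l$ and $m=m_l$. The bundle $E$ is tangent to both families of sheets. We will show that $z_l$ can be defined holomorphically on $M$.

\medskip
\noindent{\bf Step 1.} Flowing along $E$.

The $(1,1)$ vector dual to $Q|_E$ is constant in the chart of each sheet. So all its derivatives along each of the two smooth foliations by sheets are bounded. By the Fourier argument of Lemma \ref{lem:fourier}, it agrees a.e. with a smooth tensor. Hence $E$ is a smooth Hermitian bundle. It is holomorphic and flat along the sheets. Therefore it is holomorphic on $M$. Its curvature vanishes when one argument lies in $E$, since any vector is a sum of two vectors tangent to sheets.

Let $\Sigma\subset M$ be a ball transverse to the leaves of $E$. A holomorphic frame of $E$ over $\Sigma$ extends by parallel transport along these leaves to commuting holomorphic vector fields $V_1,\ldots,V_m$. By Theorem \ref{thm:rothstein}, their flow gives a meromorphic map
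$$\Psi:\Sigma\times\cc^m\dashrightarrow X.$$
For $p$ in the trace on $\Sigma$ of a typical sheet with extended chart $\Phi$, we have
\begin{equation}\label{eq:sheet}
\Psi(p,Y)=\Phi\big(\zeta(p)+A(p)Y\big).
\end{equation}
Here $\zeta$ and $A$ are holomorphic with uniform bounds, and $A$ is the matrix of the frame.

We regard $\Sigma\times\cc^m$ as the total space of $E|_\Sigma$, with its Chern connection. Along a sheet, the connection form is $A^{-1}dA$. So by \eqref{eq:sheet}, if $H$ is a vertical unit vector or the horizontal lift of a unit vector, then $\norm{d\Psi(H)}^2\leq C\,\tau\circ\Psi$. Averaging along $E$ preserves the integral of $\tau$. By Fatou's lemma, for typical $M$ there is a sequence of radii $R\to\infty$ such that
\begin{equation}\label{eq:mean}
R^{-2m}\int_{\Sigma\times B_R}\tau\circ\Psi\;d\leb=O(1).
\end{equation}

\medskip
\noindent{\bf Step 2.} The bundle $E$ is flat.

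Let $\delta_R(p,Y)=(p,RY)$. By \eqref{eq:mean}, the positive closed currents $R^{-2}\delta_R^*\Psi^*\omega$ have bounded mass on $\Sigma\times B_1$, and their horizontal traces tend to $0$. Let $\Omega$ be a cluster value. By positivity, it is annihilated by every real horizontal vector field. Being closed, it is also annihilated by their brackets.

On the other hand $C\omega\geq\theta(\alpha_l)-dd^cv_{\alpha_l}$, where $v_{\alpha_l}$ is bounded and $\theta(\alpha_l)=Q$ on the leaves of $E$. So the vertical part of $\Omega$ is at least $Q/C$. Hence brackets of horizontal fields are horizontal, which means that the curvature is zero.

\medskip
\noindent{\bf Step 3.} The dual forms are closed.

By Step 2 we may take the frame $(V_a)$ parallel and orthonormal. Then $A$ is constant along each sheet in \eqref{eq:sheet}. Put $\Theta=\Psi^*\theta(\alpha_l)$ and $\eta_a=\Theta(\cdot,\overline{\partial/\partial Y_a})$. By Lemma \ref{lem:extend}, along almost every sheet $\eta_a$ is $dY_a$ plus a form independent of $Y$. By Fubini's theorem, $\eta_a$ is invariant under translations in $Y$.

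By Cartan's formula, $\partial\Theta/\partial\overline{Y_a}$ is a constant multiple of $d\eta_a$, so it is also invariant under these translations. Thus for a test form $\phi$, the function $P(t)=\bra{\Theta,\phi(\cdot-t)}$ is real affine on $\cc^m$. Now $\Theta=\Psi^*h(\alpha_l)+dd^c(v_{\alpha_l}\circ\Psi)$, and the connection is trivial. By \eqref{eq:mean}, the mean of $\abs P$ over $B_{R/2}$ stays bounded. So $P$ is constant and $d\eta_a=0$.

The $\eta_a$ are therefore closed holomorphic forms. On $M$ they agree a.e. with $Q(\cdot,\overline{V_a})$, and their primitives define $z_l$. We construct $w_l$ for $l>j$ in the same way. Together with $z_i$ and $w_j$, these functions are holomorphic coordinates on $M$. Their differentials are dual a.e. to the splitting of $TM$ into the $E_l$ and $E'_l$, and they are affine on stable and unstable plaques. This is an affine chart.
\end{proof}

\section{Construction of the torus}\label{sec:end}

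\subsection{Absolute continuity implies Kummer}
By Theorem \ref{thm:charts} and Lemma \ref{lem:extend} with $i=j=1$, we have a meromorphic map $\Phi:\cc^k\dashrightarrow X$ such that $\Phi^*Q$ is the standard metric a.e. Let $D$ be the open set of points which are mapped into $\bigcup_{n\in\mathbb Z}f^n(U)$ and near which $\Phi$ is an affine chart. It contains almost every horizontal and almost every vertical slice.

On $D$, the density of $\Phi^*\mu$ is smooth and positive. By (P2) it is constant along both kinds of slices. Hence $\Phi^*\mu=c\leb$ with $c>0$.

Let $\Gamma$ be the group of affine automorphisms $\gamma$ of $\cc^k$ such that $\Phi\circ\gamma=\Phi$. It consists of isometries and preserves $D$. It is discrete because $\Phi$ is locally injective on $D$. If two points of $D$ have the same image, the local transition between the two charts is affine, and it belongs to $\Gamma$ by the identity principle. So $\Phi$ is injective on $D/\Gamma$, and $\Gamma$ has covolume at most $1/c$.

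By Bieberbach's theorems, the translations in $\Gamma$ form a lattice of finite index in $\Gamma$. Let $A$ be the corresponding torus and $G$ the finite quotient group. The induced meromorphic map $A/G\dashrightarrow X$ is injective on an open set of full measure, so it is bimeromorphic. In particular $A$ is Moishezon, and hence an abelian variety.

Since $f$ maps affine charts to affine charts, $f\circ\Phi=\Phi\circ g$ for an affine map $g$. This map normalizes $\Gamma$, so it descends to $A$.

It remains to see that $X\dashrightarrow A/G$ is a morphism. Take a resolution with morphisms $p:X'\to A/G$ and $q:X'\to X$. The flat metric defines a current $Q_0$ on $A/G$ with continuous local potentials. Let $R=q_*p^*Q_0$. The metric $Q$ is block diagonal for the Oseledets splitting, so the iterates of $R$ span a finite dimensional space on which $f^*$ has no eigenvalue of modulus $1$.

The construction of $\theta$ applies equally to classes in $H^{1,1}(X,\re)$, and $R=\theta(\{R\})+dd^c\psi$ with $\psi\in L^1$. After adding a constant, $\psi$ is a sum of functions of nonzero weights. By Lemma \ref{lem:weight}, $\psi=0$ a.e. for $\mu$, which we now know to be equivalent to Lebesgue measure. So $q^*R$ and $p^*Q_0$ both have continuous potentials. They agree outside an analytic set, hence everywhere. It follows that every curve contracted by $q$ is contracted by $p$, and $p$ factors through $X$. Thus $(X,f)$ is a Kummer example.

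\subsection{End of the proof of Theorem \ref{thm:main}}\label{subs:equiv}
The absolutely continuous part of $\mu$ is invariant. By ergodicity, {\em i} is therefore equivalent to $\mu\ll\leb$. This clearly implies {\em ii}, and we have just shown that it implies {\em iv}.

In a Kummer example, $f$ has the same dynamical degrees as the affine map. So the image of Haar measure has entropy $\log d_s$, and it equals $\mu$. Its exponents are those of the linear part, which gives {\em iii}.

If {\em iii} holds, then $\mu$ satisfies Pesin's formula for $f$ and for $f^{-1}$. The same is true under {\em ii}. Indeed the dimension of $\mu$ is the sum of its stable and unstable dimensions \cite{bps}, so both are maximal, and the entropy formula of \cite{ly} applies. Finally, a hyperbolic measure which satisfies Pesin's formula in both directions is absolutely continuous \cite{led, ly}. \qed

\subsection{Comments}
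Theorem \ref{thm:flat} and its proof are valid on any compact K\"ahler manifold, with $N$ replaced by $H^{1,1}(X,\re)$ and ample classes by K\"ahler classes. Projectivity is used in an essential way only in Lemma \ref{lem:big}, where hyperplane sections cut out the Fatou directions. We do not have a substitute for them, so the following remains outside the scope of our proof.

\begin{question}
Does Theorem \ref{thm:bounded} hold on all compact K\"ahler manifolds?
\end{question}

\begin{thebibliography}{99}

\bibitem{bps} L. Barreira, Ya. Pesin, J. Schmeling, {\em Dimension and product structure of hyperbolic measures}, Ann. of Math. 149 (1999).

\bibitem{bd} F. Berteloot, C. Dupont, {\em Une caract\'erisation des endomorphismes de Latt\`es par leur mesure de Green}, Comment. Math. Helv. 80 (2005).

\bibitem{cd} S. Cantat, C. Dupont, {\em Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy}, J. Eur. Math. Soc. 22 (2020).

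\bibitem{dt} H. De Th\'elin, {\em Sur les exposants de Lyapounov des applications m\'eromorphes}, Invent. Math. 172 (2008).

\bibitem{dtd} H. De Th\'elin, T.-C. Dinh, {\em Dynamics of automorphisms on compact K\"ahler manifolds}, Adv. Math. 229 (2012).

\bibitem{ds-green} T.-C. Dinh, N. Sibony, {\em Green currents for holomorphic automorphisms of compact K\"ahler manifolds}, J. Amer. Math. Soc. 18 (2005).

\bibitem{ds-super} T.-C. Dinh, N. Sibony, {\em Super-potentials for currents on compact K\"ahler manifolds and dynamics of automorphisms}, J. Algebraic Geom. 19 (2010).

\bibitem{duj} R. Dujardin, {\em Fatou directions along the Julia set for endomorphisms of $\mathbb{CP}^k$}, J. Math. Pures Appl. 98 (2012).

\bibitem{ft} S. Filip, V. Tosatti, {\em Kummer rigidity for K3 surface automorphisms via Ricci-flat metrics}, Amer. J. Math. 143 (2021).

\bibitem{ghys} \'E. Ghys, {\em Holomorphic Anosov systems}, Invent. Math. 119 (1995).

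\bibitem{hk} S. Hurder, A. Katok, {\em Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES 72 (1990).

\bibitem{jang} S. Jang, {\em Kummer rigidity for hyperk\"ahler automorphisms}, J. Mod. Dyn. 20 (2024).

\bibitem{jv} M. Jonsson, D. Varolin, {\em Stable manifolds of holomorphic diffeomorphisms}, Invent. Math. 149 (2002).

\bibitem{ks} B. Kalinin, V. Sadovskaya, {\em Normal forms for non-uniform contractions}, J. Mod. Dyn. 11 (2017).

\bibitem{kis} C. O. Kiselman, {\em The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978).

\bibitem{laz} R. Lazarsfeld, {\em Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{led} F. Ledrappier, {\em Propri\'et\'es ergodiques des mesures de Sina\"{\i}}, Publ. Math. IH\'ES 59 (1984).

\bibitem{ls} F. Ledrappier, J.-M. Strelcyn, {\em A proof of the estimation from below in Pesin's entropy formula}, Ergodic Theory Dynam. Systems 2 (1982).

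\bibitem{ly} F. Ledrappier, L.-S. Young, {\em The metric entropy of diffeomorphisms I, II}, Ann. of Math. 122 (1985).

\bibitem{shiffman} B. Shiffman, {\em Separately meromorphic mappings into compact K\"ahler manifolds}, in Contributions to complex analysis and analytic geometry, Vieweg, 1994.

\bibitem{xie} J. Xie, {\em Algebraic dynamics and recursive inequalities}, arXiv:2402.12678.

\bibitem{zdunik} A. Zdunik, {\em Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. 99 (1990).

\end{thebibliography}

\end{document}
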